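\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\nn}[1]{\llbracket #1\rrbracket}

\title{Propagation of chaos for L\'evy particles\\ with distributional interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\hrule\medskip
\noindent We prove the mean-field limit for $N$ particles that are driven by $\alpha$-stable noise, $\alpha\in(1,2]$ (Brownian motion included), and interact through a kernel that is only a distribution. For every kernel of Besov--H\"older regularity $\beta>(1-\alpha)/2$ and every initial law, the marginals of the unmollified system converge in total variation at the optimal rate $1/N$. The same holds for kernels in $L^p+L^\infty$ with $p>d/(\alpha-1)$. In the rough regime $1-\alpha<\beta<(1-\alpha)/2$ we find the sharp cutoff. The limit is valid if the kernel is regularized at a scale $\varepsilon_N\gg N^{-1/(1-\alpha-2\beta)}$, and at this scale a counterexample produces an additional constant drift.\\
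\textit{Keywords: propagation of chaos, distributional interaction, stable noise, McKean--Vlasov equations, resonant products}\\
\textit{MSC2020: 60K35, 60H10, 60G52, 60H50, 35Q84.}
\medskip\hrule

\section{Introduction}

We investigate the limit $N\to\infty$ of the particle system
\begin{equation}\label{eq:ps}
dX^j_t=V^j(X_t)\,dt+dL^j_t,\qquad V^j(x)=\frac1N\sum_{l\ne j}K(x_j-x_l),\qquad j=1,\dots,N,
\end{equation}
in $\R^d$. The $L^j$ are independent copies of a non-degenerate symmetric $\alpha$-stable process, $\alpha\in(1,2]$. The initial positions are independent with law $\mu_0$, and $K$ belongs to a Besov--H\"older space $\C^\beta$ with $\beta<0$. Propagation of chaos means that any fixed number of particles become independent, with common law $\mu^K_t$ given by
\begin{equation}\label{eq:mv}
dY_t=K*\mu^K_t(Y_t)\,dt+dL_t,\qquad \mu^K_t=\Law(Y_t),\qquad \mu^K_0=\mu_0 .
\end{equation}

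The two equations have different thresholds. Because of the convolution, \eqref{eq:mv} is well-posed in the whole subcritical range $\beta>1-\alpha$, see \cite{CJM}. The system \eqref{eq:ps} is an SDE with distributional drift, which is canonically defined in the \emph{Young regime} $\beta>(1-\alpha)/2$, see \cite{CM,KP22}. Below this value the drift has to be enhanced by a resonant product \cite{DD,CC,KP22}. Kremp and Perkowski \cite{KP23} showed that this datum is what a weak solution must record in order to be unique. They also showed that a Fourier mode which escapes to infinity can change it by a constant, and thereby change the law of the solution.

For Lipschitz kernels the mean-field limit is classical \cite{Sz}. For Brownian noise, kernels in $L^p$ are treated by Girsanov's theorem and entropy in \cite{To,HRZ}. The optimal rate $1/N$ is due to Lacker \cite{La}, for bounded kernels among others, and was extended to singular kernels in \cite{Ha,Wa}. The duality method of \cite{BDJ} applies to locally square integrable kernels. Jabin and Wang \cite{JW} allow $K\in W^{-1,\infty}$, provided that also $\operatorname{div}K\in W^{-1,\infty}$; in dimension one this forces $K$ to be bounded. Modulated energies, as in \cite{BJW}, use the particular form of Coulomb-type potentials. For fractional Brownian noise, \cite{GLM} covers $\beta>1-1/(2H)$, which is $\beta>0$ at $H=1/2$.

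For stable noise with $\alpha<2$, Girsanov's theorem cannot remove a drift. Rates are available for H\"older drifts \cite{Ca}, and convergence is known for fractional Keller--Segel kernels \cite{Sa}. More general singular kernels have been approached through moderate interaction, where $K$ is mollified at a scale above the typical particle distance $N^{-1/d}$, see \cite{Oe,ORT,HJMRZ}. To our knowledge, the mean-field limit of \eqref{eq:ps} for a general kernel of negative regularity has remained open, even for Brownian noise.

We solve this problem in the whole Young regime and determine how far one can go beyond it. The starting point is the observation of \cite{KP23} that the resonant product is the quantity to control. For the drift of \eqref{eq:ps}, that product consists of terms like $\nabla P_sK(x_j-x_l)\,K(x_j-x_{l'})$, where $P_s$ is the semigroup of the noise. If $l\ne l'$, the factors depend on different variables and their product is harmless. Only a fraction $1/N$ of the terms is singular. We show that this fraction governs the error of the mean-field approximation:
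\[
\big\|\Law(X^1_t,\dots,X^k_t)-(\mu^K_t)^{\otimes k}\big\|_{TV}\le Ck^2\,\frac{1+\Res(K)}{N}.
\]
Here $\Res(K)$ measures the size of the resonant product, while $C$ depends on $K$ only through its norm in $\C^\beta$, for an arbitrary $\beta>1-\alpha$. The quantity $\Res(K)$ is finite in the Young regime and for subcritical $L^p$ kernels. Conversely, a many-particle version of the counterexample in \cite{KP23} shows that the limit can fail when $\Res(K)$ is of order $N$.

The proof compares \eqref{eq:ps} with a nonlinear flow by differentiating the flow twice in its initial condition. This strategy is taken from \cite{MMW,CST,DT,Ca}. We apply it to a flow that keeps one law for each particle, which appears in \cite{JPS,La2} and is called the independent projection in the latter work. For this flow, a perturbation of one particle can only meet itself again after passing through a second particle. The kernel then occurs twice, and we obtain a resonant product with a factor $1/N$. The quantitative form of this statement, Proposition~\ref{prop:res}, is the main new estimate.

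Our results concern time marginals and subcritical kernels. They do not cover the Biot--Savart kernel, and the factor $k^2$ is larger than the factor $k$ obtained in \cite{La} for bounded kernels. For a general kernel in the rough regime we treat regularized systems, and not the unmollified system with a prescribed enhancement.

Section~\ref{sec:pre} collects notation and known results. Section~\ref{sec:main} states the main theorems and introduces the decoupled flow. The resonance estimate is derived in Section~\ref{sec:res}, and the main theorems are proved in Section~\ref{sec:conv}. Section~\ref{sec:fail} contains the counterexample. Two auxiliary lemmas are proved in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:pre}

Let $\E e^{\ii\xi\cdot L_t}=e^{-t\psi(\xi)}$ with $\psi(\xi)=\int_{S^{d-1}}|\xi\cdot z|^\alpha\nu(dz)$, where $\nu$ is a finite symmetric measure whose support spans $\R^d$. For $\alpha=2$ we take standard Brownian motion. We write $p_t$ for the density of $L_t$ and $P_tg=p_t*g$. The small jumps of $L_1$ have a Schwartz density and the large jumps have a first moment. Hence, by scaling,
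\begin{equation}\label{eq:heat}
\|\nabla^np_t\|_{L^1}\lesssim_n t^{-n/\alpha},\quad \|p_t\|_{L^q}\lesssim t^{-\frac d\alpha(1-\frac1q)},\quad \E|L_t|\lesssim t^{1/\alpha},\quad \E[1\wedge|L_t|^2]\lesssim t .
\end{equation}
For the last bound, use $1\wedge|x|^2\lesssim\E[1-\cos(\Xi\cdot x)]$ with a standard Gaussian vector $\Xi$.

We fix $T>0$, $M>0$ and $\beta\in(1-\alpha,0)$, and set
\[
\gamma=-\frac\beta\alpha,\qquad \vartheta=\frac{\alpha+\beta-1}{\alpha},\qquad\text{so that}\qquad \gamma,\vartheta\in(0,\tfrac12),\quad \frac1\alpha+\gamma=1-\vartheta .
\]
Constants hidden in $\lesssim$, and constants called $C$, depend only on $d,\alpha,\nu,\beta,T,M$ unless stated otherwise. They never depend on $N$ or $\mu_0$.

Let $\C^\beta=B^\beta_{\infty,\infty}$, with Littlewood--Paley blocks $\Delta_j$. We work with the norm
\[
\|g\|_\beta=\sup_{0<s\le T}s^\gamma\|P_sg\|_\infty .
\]
It is invariant under translations and under $x\mapsto-x$, it is monotone on non-negative functions, and it does not increase under convolution with a probability measure. By \eqref{eq:heat} and Bernstein's inequality, $\|P_s\Delta_jg\|_\infty\lesssim(1\wedge2^{-2j}s^{-2/\alpha})\|\Delta_jg\|_\infty$ for $s\le T$. Summation gives $\|g\|_\beta\lesssim\|g\|_{\C^\beta}$.

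For a finite signed measure $\sigma$, let $|\sigma|$ be its variation and $\|\sigma\|$ its total variation norm. We put
\[
\|\sigma\|_*=\sup\{|\langle\sigma,g\rangle|:g\in C_b,\ \|g\|_\beta\le1\},\qquad \nn{\sigma}_t=t^{-\gamma}\|\sigma\|+\|\sigma\|_* .
\]
By mollification it suffices to take $g\in C_b^\infty$ in the supremum. For a path $(\sigma_t)$, $\nn\sigma$ denotes the function $t\mapsto\nn{\sigma_t}_t$. From \eqref{eq:heat} we get, for $0\le s<t\le T$, vector measures $J$ and $K\in C_b^\infty$,
\begin{equation}\label{eq:basic}
\|P_t\sigma\|_*\le t^{-\gamma}\|\sigma\|,\qquad \nn{\nabla\cdot P_{t-s}J}_t\lesssim(t-s)^{\vartheta-1}\|J\|,\qquad \|K*\sigma\|_\infty\le\|K\|_\beta\|\sigma\|_* .
\end{equation}
Let $\I g(t)=\int_0^t(t-s)^{\vartheta-1}g(s)\,ds$. For $g\ge0$ we have $\I\I g\lesssim\I g$ on $[0,T]$. We use the following Gronwall inequality, see \cite[Lemma 7.1.1]{He}.

\begin{lemma}\label{lem:gr}
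If $g,g_0\ge0$ are integrable on $(0,T)$ and $g\le g_0+C\I g$, then $g\le g_0+C'\I g_0$, where $C'$ depends only on $C,\vartheta,T$.
\end{lemma}

For $K\in C_b^\infty$, equation \eqref{eq:mv} has a unique solution. By It\^o's formula,
\begin{equation}\label{eq:mild}
\mu^K_t=P_t\mu_0-\int_0^t\nabla\cdot P_{t-s}\big((K*\mu^K_s)\,\mu^K_s\big)\,ds .
\end{equation}
The next lemma is a simple version of estimates in \cite{CJM}.

\begin{lemma}\label{lem:mv}
Let $K,K'\in C_b^\infty$ with $\|K\|_\beta,\|K'\|_\beta\le M$. Then $\|\mu^K_t\|_*\lesssim t^{-\gamma}$ and $\|\mu^K_t-\mu^{K'}_t\|\lesssim\|K-K'\|_\beta$ for $t\in(0,T]$.
\end{lemma}

\begin{proof}
By \eqref{eq:mild} and \eqref{eq:basic}, the function $g(t)=\|\mu^K_t\|_*$ satisfies $g\le t^{-\gamma}+C\I g$. It is integrable because $K$ is bounded, so Lemma~\ref{lem:gr} gives the first claim. The difference $\sigma=\mu^K-\mu^{K'}$ has the flux
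\[
(K*\mu^K)\sigma+(K*\sigma)\mu^{K'}+((K-K')*\mu^{K'})\mu^{K'} .
\]
Its total variation at time $s$ is $\lesssim\nn\sigma(s)+s^{-\gamma}\|K-K'\|_\beta$. Lemma~\ref{lem:gr} yields $\nn\sigma(t)\lesssim t^{-\gamma}\|K-K'\|_\beta$.
\end{proof}

If $K\in\C^\beta$, then $P_\varepsilon K\to K$ in $\C^{\beta'}$ for every $\beta'<\beta$. We apply Lemma~\ref{lem:mv} with some $\beta'\in(1-\alpha,\beta)$ and define $\mu^K_t=\lim_{\varepsilon\to0}\mu^{P_\varepsilon K}_t$ in total variation. The limit solves \eqref{eq:mild}, and Lemma~\ref{lem:mv} extends to such kernels.

Finally, we recall the meaning of \eqref{eq:ps} in the Young regime.

\begin{theorem}[{\cite[Theorem 4.2]{KP22}, \cite[Sections 2 and 6]{KP23}}]\label{thm:kp}
Let $\beta\in(\frac{1-\alpha}2,0)$ and $V\in\C^\beta(\R^D;\R^D)$, and consider $dX=V(X)dt+dL$ with a non-degenerate symmetric $\alpha$-stable process in $\R^D$. For every starting point $x$, the associated martingale problem has a unique solution, which is also the unique canonical weak solution. Suppose that $V^n\in C_b^\infty$ converges to $V$ in $\C^{\beta'}$ for some $\beta'\in(\frac{1-\alpha}2,\beta]$. Then the corresponding solutions satisfy $\E_xF(X^n_t)\to\E_xF(X_t)$ for all $F\in C_b^\infty$.
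\end{theorem}

This applies to \eqref{eq:ps} with $D=Nd$. Indeed, $(L^1,\dots,L^N)$ is non-degenerate, and $K\mapsto K(x_j-x_l)$ maps $\C^\beta(\R^d)$ continuously into $\C^\beta(\R^{Nd})$.

\section{Mean-field limits and the decoupled flow}\label{sec:main}

We first define the quantity that controls the error.

\begin{definition}[Size of the resonance]
For $K\in\C^\beta$ let
\[
\kappa(s)=\big\|\,|P_sK|\,\big\|_\beta,\qquad \Res(K)=\int_0^Ts^{\vartheta-1}\kappa(s)\,ds .
\]
\end{definition}

\begin{remark}\label{rem:R}
Since $\|\nabla P_sK\|_\infty\lesssim s^{\vartheta-1}\|K\|_\beta$, the product $\|K\|_\beta\Res(K)$ dominates $\int_0^T\|\,|\nabla P_sK|\,|P_sK|\,\|_\beta\,ds$. This is an absolute version of the resonant product in \cite{KP23}. The function $\kappa$ is non-increasing, and $\Res(P_\varepsilon K)\le\Res(K)$. We will use two bounds.
\begin{enumerate}
\item[1.)] We have $\kappa(s)\lesssim\|P_sK\|_\infty\le s^{-\gamma}\|K\|_\beta$. Thus $\Res(K)\lesssim_\beta\|K\|_\beta$ if $\vartheta>\gamma$, which is exactly the Young condition $\beta>\frac{1-\alpha}2$.
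\item[2.)] If $K$ is a function or a measure, then $\|K\|_\beta+\Res(K)\lesssim\|\,|K|\,\|_\beta$. By \eqref{eq:heat}, the right-hand side is finite for $K\in L^p+L^\infty$ and $\beta=-d/p$.
\end{enumerate}
\end{remark}

Let $N\ge2$ and $1\le k\le N$. For a solution $X$ of \eqref{eq:ps} we write $\mu^{N,k}_t=\Law(X^1_t,\dots,X^k_t)$. The following theorem is our main estimate. Its kernel is smooth, but no smoothness enters the constant.

\begin{theorem}\label{thm:main}
Let $\alpha\in(1,2]$, $\beta\in(1-\alpha,0)$, and let $K\in C_b^\infty$ with $\|K\|_\beta\le M$. Then, for every initial law $\mu_0$,
\[
\sup_{t\le T}\big\|\mu^{N,k}_t-(\mu^K_t)^{\otimes k}\big\|\le Ck^2\,\frac{1+\Res(K)}N .
\]
\end{theorem}

The second theorem concerns unmollified systems.

\begin{theorem}\label{thm:nocut}
Let $\alpha\in(1,2]$ and assume one of the following.
\begin{enumerate}
\item[1.)] $K\in\C^\beta$ with $\beta\in(\frac{1-\alpha}2,0)$, and $X$ is the solution of \eqref{eq:ps} from Theorem~\ref{thm:kp}.
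\item[2.)] $K\in L^p+L^\infty$ with $\frac d{\alpha-1}<p<\infty$, and $X$ is any weak solution of \eqref{eq:ps} such that $\E\int_0^T|V(X_s)|\,ds<\infty$.
\end{enumerate}
Then there is a constant $C$, independent of $N$, $k$ and $\mu_0$, such that
\[
\sup_{t\le T}\big\|\mu^{N,k}_t-(\mu^K_t)^{\otimes k}\big\|\le\frac{Ck^2}N .
\]
\end{theorem}

\begin{remark}
The order $1/N$ is attained already for a non-zero constant kernel. Part 2.) includes all kernels with $|K(x)|\lesssim1+|x|^{-s}$ for some $s<\alpha-1$, attractive or not. With $k=2$ we obtain $\E|\frac1N\sum_j\varphi(X^j_t)-\langle\mu^K_t,\varphi\rangle|^2\le C\|\varphi\|_\infty^2/N$ for all bounded measurable $\varphi$.
\end{remark}

In the rough regime we call $K_N\in C_b^\infty$ a \emph{regularization of $K\in\C^\beta$ at scale $\varepsilon_N\in(0,1]$} if
\begin{equation}\label{eq:reg}
\|K_N\|_\beta\le M,\qquad \|K_N\|_\infty\le M\varepsilon_N^\beta,\qquad \|K_N-K\|_{\beta'}\to0\ \text{ for some }\beta'\in(1-\alpha,\beta).
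\end{equation}
The usual mollifications at a scale $\varepsilon_N\to0$ are examples.

\begin{theorem}\label{thm:cut}
Let $\beta\in(1-\alpha,\frac{1-\alpha}2)$, and let $X$ solve \eqref{eq:ps} with a kernel $K_N$ that satisfies \eqref{eq:reg}. Then, with $C$ depending also on $\beta'$,
\[
\sup_{t\le T}\big\|\mu^{N,k}_t-(\mu^K_t)^{\otimes k}\big\|\le C\Big(k^2\,\frac{\varepsilon_N^{2\beta+\alpha-1}}N+k\|K_N-K\|_{\beta'}\Big).
\]
In particular, propagation of chaos holds if $\varepsilon_N\gg N^{-1/(1-\alpha-2\beta)}$.
\end{theorem}

The threshold does not depend on $d$. Since $1-\alpha-2\beta<1$, the choice $\varepsilon_N=1/N$ is always allowed. Theorem~\ref{thm:fail} shows that the threshold is sharp.

From now until the end of the proof of Theorem~\ref{thm:main}, we fix $K\in C_b^\infty$ with $\|K\|_\beta\le M$.

\begin{definition}[Decoupled flow]
Let $\boldsymbol\mu=(\mu^1,\dots,\mu^N)$ be probability measures on $\R^d$. We set $S_t\boldsymbol\mu=(\mu^1_t,\dots,\mu^N_t)$, where $\mu^j_t=\Law(Y^j_t)$ and
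\[
dY^j_t=b^j_t(Y^j_t)\,dt+dL^j_t,\qquad b^j_t=\frac1N\sum_{l\ne j}K*\mu^l_t,\qquad Y^j_0\sim\mu^j .
\]
\end{definition}

This system is well-posed by Picard iteration, and $S_{t+s}=S_tS_s$. By synchronous coupling, $S_t$ is Lipschitz for the Wasserstein distance $W_1$, with a constant that depends on $K$ but is uniform in $t\le T$. If all $\mu^j$ equal $\mu_0$, then $\mu^j_t=\mu^{(1-1/N)K}_t$. As in \eqref{eq:mild},
\begin{equation}\label{eq:dec}
\mu^j_t=P_t\mu^j-\int_0^t\nabla\cdot P_{t-s}(b^j_s\mu^j_s)\,ds .
\end{equation}
The first argument in the proof of Lemma~\ref{lem:mv}, applied to $\max_j\|\mu^j_t\|_*$, shows that uniformly in $\boldsymbol\mu$
\begin{equation}\label{eq:b}
\|\mu^j_t\|_*+\|b^j_t\|_\infty\lesssim t^{-\gamma}.
\end{equation}
The proof of the next lemma is given in Appendix~\ref{app}.

\begin{lemma}\label{lem:diff}
Near every tuple of probability measures, $\boldsymbol\mu\mapsto(S_t\boldsymbol\mu)_{t\in(0,T]}$ extends to a smooth map from signed measures, with the total variation norm, into $C_b((0,T];L^1)^N$. Its derivatives solve the equations obtained by differentiating \eqref{eq:dec}.
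\end{lemma}

\section{A resonance estimate}\label{sec:res}

In this section we bound the response of the decoupled flow to a perturbation of one particle. Fix an index $i$, probability measures $\pi^1,\dots,\pi^N$, a finite signed measure $\eta$, and a bounded function $h$ such that
\begin{equation}\label{eq:h}
\|P_t\eta\|\le h(t),\qquad t\mapsto t^{1/\alpha}h(t)\ \text{ is non-decreasing}.
\end{equation}
For $s\le t$ it follows that
\begin{equation}\label{eq:h2}
s^{-\gamma}h(s)\le t^{1/\alpha}h(t)\,s^{\vartheta-1},\qquad\text{and hence}\qquad \I[s^{-\gamma}h](t)\lesssim t^{-\gamma}h(t).
\end{equation}
Given $x\in\R^{Nd}$, we start the flow from $\mu^j=\delta_{x_j}*\pi^j$. Let $m^j_t$ and $n^j_t$ be the first and second derivative of $\mu^j_t$ when $\mu^i$ is varied in the direction $\delta_{x_i}*\eta$. With $c^j=\frac1N\sum_{l\ne j}K*m^l$ and $J^j=b^jm^j+c^j\mu^j$, they solve
\begin{align}
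m^j_t&=\mathbf 1_{j=i}P_t(\delta_{x_i}*\eta)-\int_0^t\nabla\cdot P_{t-s}J^j_s\,ds,\label{eq:m}\\
n^j_t&=-\int_0^t\nabla\cdot P_{t-s}\Big(b^j_sn^j_s+\frac1N\sum_{l\ne j}(K*n^l_s)\mu^j_s+2c^j_sm^j_s\Big)ds.\label{eq:n}
\end{align}
Both systems are covered by the following lemma.

\begin{lemma}\label{lem:lin}
Let $A\subset\{1,\dots,N\}$. Suppose that $\sigma^j$, $j\in A$, are bounded in total variation and solve
\[
\sigma^j_t=\sigma^{j,0}_t-\int_0^t\nabla\cdot P_{t-s}\Big(b^j_s\sigma^j_s+\frac1N\sum_{l\in A\setminus\{j\}}(K*\sigma^l_s)\mu^j_s+q^j_s\Big)ds,
\]
where $F^j=\nn{\sigma^{j,0}}+\|q^j\|$ is integrable in time. Then
\[
\nn{\sigma^j}\le\nn{\sigma^{j,0}}+C\,\I\Big[F^j+\frac1N\sum_{l\in A}F^l\Big].
\]
\end{lemma}

\begin{proof}
The functions $\nn{\sigma^j}$ are integrable because $K$ is bounded. Let $\Sigma=\frac1N\sum_{l\in A}\nn{\sigma^l}$. By \eqref{eq:basic} and \eqref{eq:b},
\[
\nn{\sigma^j}\le\nn{\sigma^{j,0}}+C\,\I\big[\nn{\sigma^j}+\Sigma+\|q^j\|\big].
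\]
Averaging over $j$ and using Lemma~\ref{lem:gr}, we find $\I\Sigma\lesssim\I[\frac1N\sum_lF^l]$. We insert this in the display and apply Lemma~\ref{lem:gr} once more.
\end{proof}

Put $\chi_j=\mathbf 1_{j=i}+1/N$. By \eqref{eq:basic} and \eqref{eq:h},
\[
\nn{P_t\eta}_t\le t^{-\gamma}h(t)+(t/2)^{-\gamma}h(t/2)\lesssim t^{-\gamma}h(t).
\]
Lemma~\ref{lem:lin} and \eqref{eq:h2} therefore give, uniformly in $x$,
\begin{equation}\label{eq:crude}
\nn{m^j_t}_t\lesssim\chi_j\,t^{-\gamma}h(t),\qquad \|m^j_t\|\lesssim\chi_j\,h(t),\qquad \|c^j_t\|_\infty\lesssim\frac1N\,t^{-\gamma}h(t).
\end{equation}
We also need to dominate the flow by measures that depend on $x$ only through a translation. The proof is deferred to Appendix~\ref{app}.

\begin{lemma}\label{lem:loc}
There are positive measures $\bar\mu^j_t$ and $\bar J_t$, not depending on $x$, such that
\[
\mu^j_t\le\delta_{x_j}*\bar\mu^j_t,\qquad |J^i_t|\le\delta_{x_i}*\bar J_t,\qquad \|\bar\mu^j_t\|\lesssim1,\qquad \|\bar J_t\|\lesssim t^{-\gamma}h(t).
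\]
\end{lemma}

Every quadratic term below contains a factor $m^l$ with $l\ne i$. This factor is generated by the kernel, so the kernel appears twice. We estimate one copy in $\|\cdot\|_\beta$ and average the other over the configuration.

\begin{proposition}\label{prop:res}
Let $x=\xi$ be a random vector in $\R^{Nd}$. Let $\lambda$ be a function such that $\ell(s)=s^{-1/\alpha}\lambda(s/2)$ is integrable and
\begin{equation}\label{eq:lambda}
\E\big|P_sK(\xi^j-\xi^l+y)\big|\le\lambda(s)\qquad\text{for all }j\ne l,\ y\in\R^d,\ s\in(0,T].
\end{equation}
Set $R(t)=t^{1/\alpha}h(t)^2\,\I\ell(t)$. Then, for all $j\ne l$,
\[
\E\nn{n^j_t}_t\lesssim\frac{\chi_j}N\,\I R(t),\qquad t^\gamma\,\E\big[\nn{m^j_t}_t\nn{m^l_t}_t\big]\lesssim\frac{\chi_j+\chi_l}N\,R(t).
\]
\end{proposition}

\begin{proof}
For $j\ne i$ let $a_j(s)=\langle\mu^j_s,|K*m^i_s|\rangle$. In \eqref{eq:m} we split each semigroup in two and let one half act on $K$. This gives
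\[
|K*m^i_s|\le|P_{s/2}K|*\delta_{x_i}*|P_{s/2}\eta|+\int_0^s|P_{(s-r)/2}K|*|\nabla p_{(s-r)/2}|*|J^i_r|\,dr .
\]
We integrate against $\mu^j_s$ and use Lemma~\ref{lem:loc}. The resulting bound is a superposition of terms $|P_{s'}K(x_j-x_i+y)|$, with weights that do not depend on $x$. So \eqref{eq:lambda} and \eqref{eq:h2} imply
\[
\E a_j(s)\lesssim h(s)\lambda(s/2)+\int_0^s\ell(s-r)\,r^{-\gamma}h(r)\,dr\lesssim s^{1/\alpha}h(s)\,(\ell+\I\ell)(s).
\]

The family $(m^j)_{j\ne i}$ solves the system of Lemma~\ref{lem:lin} with $A=\{j\ne i\}$, $\sigma^{j,0}=0$ and $q^j=\frac1N(K*m^i)\mu^j$. Here $\|q^j\|=a_j/N$. Since $s^{1/\alpha}h(s)$ is non-decreasing and $\I\I\ell\lesssim\I\ell$, we obtain
\begin{equation}\label{eq:fine}
\E\nn{m^j_t}_t\lesssim\frac1N\,t^{1/\alpha}h(t)\,\I\ell(t),\qquad j\ne i .
\end{equation}
One of two distinct indices differs from $i$. Using \eqref{eq:fine} for that index and \eqref{eq:crude} for the other proves the second claim.

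Next we bound the source $q^j=2c^jm^j$ in \eqref{eq:n}. By \eqref{eq:basic} and \eqref{eq:crude},
\[
\|q^i_t\|\lesssim h(t)\,\frac1N\sum_{l\ne i}\nn{m^l_t}_t,\qquad \|q^j_t\|\lesssim\frac1N\,t^{-\gamma}h(t)\,\|m^j_t\|\le\frac1N\,h(t)\,\nn{m^j_t}_t\quad(j\ne i).
\]
With \eqref{eq:fine}, this gives $\E\|q^j_t\|\lesssim\chi_jR(t)/N$ for every $j$. Since $\frac1N\sum_l\chi_l=2/N\le2\chi_j$, the first claim follows from Lemma~\ref{lem:lin}.
\end{proof}

\section{Convergence of the particle system}\label{sec:conv}

We consider test functions $f\in C_b^\infty(\R^{kd})$ of two types, each with a non-decreasing weight $W$:
\begin{enumerate}
\item[(a)] $\|f\|_\infty\le1$, with $W(t)=t^\gamma$;
\item[(b)] $k=2$ and $f(x_1,x_2)=g(x_1-x_2)$ with $\|g\|_\beta\le1$, with $W(t)=1$.
\end{enumerate}
Type (a) gives the total variation estimate. Type (b) serves to verify \eqref{eq:lambda} along the particle system. Let
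\[
U(t,\boldsymbol\mu)=\langle\mu^1_t\otimes\dots\otimes\mu^k_t,f\rangle,\qquad u(t,x)=U(t,\delta_{x_1},\dots,\delta_{x_N}).
\]
The next lemma shows that $U$ is almost affine in each of its arguments.

\begin{lemma}\label{lem:gap}
Let $\xi$, $\lambda$ and $\ell$ be as in Proposition~\ref{prop:res}. Let $\zeta^1,\dots,\zeta^N$ be independent with law $\pi$ and independent of $\xi$. Put
\[
H(s)=\E\big[1\wedge|\zeta^1-\zeta^2|^2s^{-2/\alpha}\big],\qquad \bar R(s)=s^{1/\alpha}H(s)\,\I\ell(s).
\]
Then, for $t\in(0,T]$,
\[
\big|\E u(t,\xi+\zeta)-\E U(t,\delta_{\xi^1}*\pi,\dots,\delta_{\xi^N}*\pi)\big|\lesssim\frac{k^2}N\,W(t)\,(\bar R+\I\bar R)(t).
\]
For $t=0$ the left-hand side vanishes.
\end{lemma}

\begin{proof}
The last claim holds because $U(0,\cdot)$ is multilinear. For $t>0$ we use Lindeberg's method and replace $\pi$ by $\delta_{\zeta^i}$ for one index at a time. In step $i$, let
\[
\eta=\delta_{\zeta^i}-\pi,\qquad \pi^l=\delta_{\zeta^l}\ \ (l<i),\qquad \pi^i=\pi+\theta\eta,\qquad \pi^l=\pi\ \ (l>i),
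\]
where $\theta\in[0,1]$. We expand $U(t,\delta_{\xi^1}*\pi^1,\dots,\delta_{\xi^N}*\pi^N)$ in $\theta$ to second order.

At $\theta=0$ the coefficients of the linear system \eqref{eq:m} do not depend on $\zeta^i$, and $\eta$ has mean zero. Averaging the system over $\zeta^i$ shows that the $m^j$ have mean zero. Hence the first-order term does not contribute.

The second derivative is a sum of terms in which one factor $\mu^j_t$ is replaced by $n^j_t$, or two factors are replaced by $m^j_t$ and $m^l_t$. For both types of $f$, it is bounded by
\[
W(t)\Big(\sum_{j\le k}\nn{n^j_t}_t+\sum_{j\ne l\le k}t^\gamma\nn{m^j_t}_t\nn{m^l_t}_t\Big).
\]
For type (a) we have estimated all factors in total variation. For type (b) we have estimated one perturbed factor in $\|\cdot\|_*$ and the other factor in total variation.

By \eqref{eq:heat}, condition \eqref{eq:h} holds with $h(s)=C\int(1\wedge|\zeta^i-z|s^{-1/\alpha})\,\pi(dz)$. Jensen's inequality gives $\E h(s)^2\lesssim H(s)$. We apply Proposition~\ref{prop:res} conditionally on $\zeta$ and then average over $\zeta$. Step $i$ contributes at most
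\[
\frac CN\,W(t)\,(\I\bar R+k\bar R)(t)\sum_{j\le k}\Big(\mathbf 1_{j=i}+\frac1N\Big).
\]
The last sums add up to $2k$ as $i$ runs from $1$ to $N$.
\end{proof}

We record an elementary bound. Let $X$ be a weak solution of \eqref{eq:ps} with integrable drift. It\^o's formula for $s\mapsto P_{2(t-s)}g(X^j_s-X^l_s)$ gives
\begin{equation}\label{eq:pair}
\|\Law(X^j_t-X^l_t)\|_*\le t^{-\gamma}+C\,\I\big[\E|V(X_\cdot)|\big](t),\qquad j\ne l .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Q=\sup_{0<t\le T}t^\gamma\|\Law(X^1_t-X^2_t)\|_*$. It is finite by \eqref{eq:pair}, because $K$ is bounded. Fix $t\in(0,T]$ and a test function $f$ of type (a) or (b). We write $C_K$ and $O_K$ for constants that may also depend on $N$, $f$ and the smoothness of $K$.

\emph{One time step.} Let $\tau=t/n$ with $n\ge4$. For $r\in\{0,\tau,\dots,t-\tau\}$, put $s=t-r-\tau$ and
\[
D_r=\E u(s,X_{r+\tau})-\E u(s+\tau,X_r),\qquad\text{so that}\qquad \sum_rD_r=\langle\mu^{N,k}_t,f\rangle-\E u(t,X_0).
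\]
Let $\xi=X_r+\tau V(X_r)$ and $\zeta^j=L^j_{r+\tau}-L^j_r$. The kernel is bounded and Lipschitz, and $\E|L_\tau|\lesssim\tau^{1/\alpha}$. Freezing the drift during one step therefore gives
\[
\E|X_{r+\tau}-\xi-\zeta|\le C_K\tau^{1+1/\alpha}.
\]
The decoupled system started from $(\delta_{x_j})_j$ has the same initial drift $V(x)$. So for the same reason, its $j$-th law at time $\tau$ is within $C_K\tau^{1+1/\alpha}$ of $\delta_{x_j+\tau V^j(x)}*p_\tau$ in $W_1$. By the flow property and the Lipschitz continuity of $S_s$,
\[
D_r=\E u(s,\xi+\zeta)-\E U(s,\delta_{\xi^1}*p_\tau,\dots,\delta_{\xi^N}*p_\tau)+O_K(\tau^{1+1/\alpha}).
\]

We apply Lemma~\ref{lem:gap} with $\pi=p_\tau$. Scaling and \eqref{eq:heat} give $H(s')\lesssim\tau/s'$. For $r>0$, exchangeability and the definition of $Q$ show that \eqref{eq:lambda} holds with
\[
\lambda(s')=Qr^{-\gamma}\kappa(s')+C_K\tau .
\]
Consequently $\bar R(s')\lesssim\tau Qr^{-\gamma}R_0(s')+C_K\tau^2(s')^{\vartheta-1}$, where
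\[
R_0(s')=(s')^{\vartheta-1}\int_0^1(1-v)^{\vartheta-1}v^{-1/\alpha}\kappa(s'v/2)\,dv .
\]
With $G=R_0+\I R_0$, we obtain for $0<r<t-\tau$
\begin{equation}\label{eq:step}
|D_r|\le\frac{Ck^2}N\,W(t)\,Q\,\tau r^{-\gamma}G(s)+C_K\big(\tau^2s^{\vartheta-1}+\tau^{1+1/\alpha}\big).
\end{equation}
The two remaining terms tend to zero as $n\to\infty$. For $r=0$ this follows by taking $\lambda=\|K\|_\infty$. For $r=t-\tau$ we have $s=0$ and use the last claim of Lemma~\ref{lem:gap}.

\emph{Summation.} Since $\kappa$ is non-increasing, $R_0(s)$ is $s^{\vartheta-1}$ times a non-increasing function. By scaling, $\I R_0(s)$ is $s^{2\vartheta-1}$ times a non-increasing function. As $\vartheta<\frac12$, the function $G$ is non-increasing. Moreover, $\frac1\alpha+\vartheta=1-\gamma<1$ gives
\[
\int_0^TG\lesssim\int_0^TR_0\lesssim\Res(K)\int_0^1(1-v)^{\vartheta-1}v^{-1/\alpha-\vartheta}\,dv\lesssim\Res(K).
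\]
For $r\ge t/2$ we use $r^{-\gamma}\lesssim t^{-\gamma}$ and $\sum\tau G(s)\le\int_0^TG$. For $r<t/2$ we have $s\ge t/4$, so we use $G(s)\le\frac4t\int_0^TG$ and $\sum\tau r^{-\gamma}\lesssim t^{1-\gamma}$. Summing \eqref{eq:step} and letting $n\to\infty$, we find
\[
\big|\langle\mu^{N,k}_t,f\rangle-\E u(t,X_0)\big|\lesssim\frac{k^2}N\,W(t)\,t^{-\gamma}\,Q\,\Res(K).
\]

\emph{The initial condition.} We apply Lemma~\ref{lem:gap} with $\xi=0$, $\pi=\mu_0$ and $\lambda(s)=Ms^{-\gamma}$. Then $H\le1$ and $\ell(s)\lesssim s^{\vartheta-1}$, so $\bar R(s)\lesssim s^{\vartheta-\gamma}$ and $(\bar R+\I\bar R)(t)\lesssim t^{-\gamma}$. With $\tilde\mu=\mu^{(1-1/N)K}$, we arrive at
\begin{equation}\label{eq:key}
\big|\langle\mu^{N,k}_t-\tilde\mu_t^{\otimes k},f\rangle\big|\lesssim\frac{k^2}N\,W(t)\,t^{-\gamma}\big(1+Q\,\Res(K)\big).
\end{equation}

\emph{Closing the estimate.} For $f$ of type (b), Lemma~\ref{lem:mv} gives $|\langle\tilde\mu_t^{\otimes2},f\rangle|\le\|\tilde\mu_t\|_*\lesssim t^{-\gamma}$. Hence \eqref{eq:key} implies
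\[
Q\le C_1+\frac{C_1}N\,Q\,\Res(K),
\]
with $C_1$ depending only on $d,\alpha,\nu,\beta,T,M$. If $C_1\Res(K)>N/2$, the theorem is trivial, since the total variation distance is at most $2$. Otherwise $Q\le2C_1$. We then use \eqref{eq:key} with $f$ of type (a), for which $W(t)t^{-\gamma}=1$. It remains to note that $\|\tilde\mu_t^{\otimes k}-(\mu^K_t)^{\otimes k}\|\lesssim k/N$ by Lemma~\ref{lem:mv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nocut}]
In case 2.) let $\beta=-d/p$. Let $X^\varepsilon$ be the system with kernel $P_\varepsilon K$ and drift $V^\varepsilon$. By Remark~\ref{rem:R}, the bound of Theorem~\ref{thm:main} for $X^\varepsilon$ is uniform in $\varepsilon$. Also $\mu^{P_\varepsilon K}_t\to\mu^K_t$ in total variation. It is therefore enough to show, for fixed $N$, that
\[
\E F(X^\varepsilon_t)\to\E F(X_t)\qquad\text{for all }F\in C_b^\infty(\R^{Nd}).
\]
In case 1.) this follows from Theorem~\ref{thm:kp} and dominated convergence in the starting point.

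In case 2.), constants may now depend on $N$, $K$, $F$ and $X$. Integrating \eqref{eq:pair} in time gives
\[
\Big|\E\int_0^Tg(X^j_s-X^l_s)\,ds\Big|\le C\|g\|_\beta\le C\|g\|_{L^p},\qquad g\in C_c^\infty .
\]
So the expected occupation measure of $X^j-X^l$ has a density in $L^1\cap L^{p/(p-1)}$. The $L^p$ part of $P_\varepsilon K$ converges in $L^p$, and the bounded part converges boundedly and locally in measure. It follows that $\E\int_0^T|V-V^\varepsilon|(X_s)\,ds\to0$.

Let $w^\varepsilon_s(x)=\E_xF(X^\varepsilon_{t-s})$, which is a classical solution of the backward equation with drift $V^\varepsilon$. Let $\mathbf P$ be the semigroup of $(L^1,\dots,L^N)$. We have $\|\mathbf P_r|V^\varepsilon|\|_\infty\le Cr^{-\gamma}$ uniformly in $\varepsilon$. Duhamel's formula then gives
\[
\|\nabla w^\varepsilon_s\|_\infty\le\|\nabla F\|_\infty+C\int_s^t(r-s)^{\vartheta-1}\|\nabla w^\varepsilon_r\|_\infty\,dr .
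\]
By Lemma~\ref{lem:gr}, $\nabla w^\varepsilon$ is bounded uniformly in $\varepsilon$. It\^o's formula now yields
\[
\E F(X_t)-\E F(X^\varepsilon_t)=\E\int_0^t\big((V-V^\varepsilon)\cdot\nabla w^\varepsilon_s\big)(X_s)\,ds\to0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Here $\vartheta<\gamma$. By \eqref{eq:reg} and Remark~\ref{rem:R},
\[
\Res(K_N)\lesssim\int_0^\infty s^{\vartheta-1}\big(s^{-\gamma}\wedge\varepsilon_N^\beta\big)\,ds\lesssim\varepsilon_N^{\beta+\alpha\vartheta}=\varepsilon_N^{2\beta+\alpha-1}.
\]
We conclude with Theorem~\ref{thm:main} and with Lemma~\ref{lem:mv} for the exponent $\beta'$.
\end{proof}

\section{Failure of the mean-field limit in the rough regime}\label{sec:fail}

We now show that the scale in Theorem~\ref{thm:cut} cannot be reached. As in \cite[Section 6]{KP23}, we use a single Fourier mode that tends to zero as a distribution while its resonant product survives.

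Let $\beta\in(1-\alpha,\frac{1-\alpha}2)$, let $e_1$ be the first unit vector, and let $c_0=\psi(e_1)>0$. Define $\Lambda=\Lambda_N$ by $\Lambda^{1-\alpha-2\beta}=c_0N$, and set
\[
A=\Lambda^{-\beta},\qquad \omega=c_0\Lambda^\alpha,\qquad g=\frac{A\Lambda}\omega,\qquad K_N(x)=A\big(\cos(\Lambda x\cdot e_1)+\sin(\Lambda x\cdot e_1)\big)e_1 .
\]
Then
\begin{equation}\label{eq:par}
g\to0,\qquad Ag=N,\qquad \frac{A^2}{\omega N}=\frac1\Lambda .
\end{equation}
We have $\|P_sK_N\|_\infty=\sqrt2Ae^{-\omega s}$. So for large $N$, $K_N$ is a regularization of $K=0$ at scale $\varepsilon_N=1/\Lambda=(c_0N)^{-1/(1-\alpha-2\beta)}$.

Let $X$ solve \eqref{eq:ps} with kernel $K_N$ and standard Gaussian $\mu_0$. We introduce
\[
z_j=e^{\ii\Lambda(X^j_t\cdot e_1+At/N)},\qquad \rho_m=\frac1N\sum_jz_j^m,\qquad a=1-\ii,\qquad w_j=\operatorname{Re}(az_j\bar\rho_1).
\]
The drift of particle $j$ is $A(w_j-1/N)e_1$. Hence, for $s\le t$,
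\begin{equation}\label{eq:z}
z_j(t)=z_j(s)\exp\Big(\ii\Lambda(L^j_t-L^j_s)\cdot e_1+\ii\omega g\int_s^tw_j\,dr\Big),\qquad |w_j|\le\sqrt2|\rho_1| .
\end{equation}
We state the required averaging lemma first and prove it after the theorem.

\begin{lemma}\label{lem:avg}
For large $N$ and $m=1,2$, we have $\sup_t\|\rho_m(t)\|_{L^4(\mathbb P)}\lesssim N^{-1/2}$. Moreover, each of the processes
\[
F_1=N|\rho_1|^2-1,\qquad F_2=Nz_1^2\bar\rho_1^2,\qquad F_3=Nz_1\rho_1\bar\rho_2
\]
satisfies $\int_0^tF\,ds\to0$ in $L^2(\mathbb P)$ as $N\to\infty$.
\end{lemma}

\begin{theorem}\label{thm:fail}
Let $\alpha\in(1,2]$, $d\ge1$ and $\beta\in(1-\alpha,\frac{1-\alpha}2)$. For the system above, every $j$ and every $t\le T$,
\[
X^j_t-X^j_0-L^j_t\to-\frac t2\,e_1\qquad\text{in }L^2(\mathbb P).
\]
In particular, for $t>0$, $\mu^{N,1}_t$ does not converge to the mean-field law $\mu^0_t=\Law(X^1_0+L^1_t)$.
\end{theorem}

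\begin{proof}
We may take $j=1$. Let $D=\frac1N\sum_{l\ne1}z_1\bar z_l=z_1\bar\rho_1-1/N$. Then
\[
X^1_t-X^1_0-L^1_t=\operatorname{Re}\Big(aA\int_0^tD\,ds\Big)e_1 .
\]
By \eqref{eq:z} and It\^o's formula, $dz_j=\omega(-1+\ii gw_j)z_j\,dt+dM^j$. The martingales $M^j$ have predictable bracket $\langle M^j,\bar M^j\rangle_t=2\omega t$, and they have no covariation for different $j$. It follows that
\[
dD=\omega(-2D+\ii gB)\,dt+dM^D,\qquad B=\frac1N\sum_l(w_1-w_l)z_1\bar z_l ,
\]
where, by Lemma~\ref{lem:avg},
\[
\E|M^D_t|^2\le2\omega\int_0^t\big(\E|\rho_1-z_1/N|^2+1/N\big)\,ds\lesssim\frac\omega N .
\]
Inserting $2w_l=az_l\bar\rho_1+\bar a\bar z_l\rho_1$, we compute
\[
2B=-aD+\frac1N\big(\bar a-a+\bar aF_1+aF_2-\bar aF_3\big).
\]
We integrate the equation for $D$ and multiply by $A/\omega$. Using $Ag=N$ and $\bar a-a=2\ii$, we get
\[
\Big(2+\frac{\ii ga}2\Big)A\int_0^tD\,ds=-t+\frac\ii2\int_0^t(\bar aF_1+aF_2-\bar aF_3)\,ds+\frac A\omega\big(M^D_t-D_t+D_0\big).
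\]
The integral on the right tends to zero by Lemma~\ref{lem:avg}. By \eqref{eq:par}, the last term has $L^2$ norm $\lesssim A(\omega N)^{-1/2}=\Lambda^{-1/2}$. Thus $A\int_0^tD\,ds\to-t/2$, and the claim follows from $\operatorname{Re}a=1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:avg}]
For $s\le t$ let $z_j^0=z_j(s)e^{\ii\Lambda(L^j_t-L^j_s)\cdot e_1}$. Define $\rho^0_m$ and $F^0$ by using $z^0_j$ in place of $z_j(t)$. We write $\E_s$ for the conditional expectation given the past up to time $s$, and $\|\cdot\|_q$ for the norm in $L^q(\mathbb P)$. Given that past, the $z^0_j$ are independent, with $\E_s(z_j^0)^m=e^{-m^\alpha\omega(t-s)}z_j(s)^m$.

Let $\Theta=\sup_{t}\max_{m=1,2}\|\rho_m(t)\|_4$, which is at most $1$. The fourth moment bound for sums of independent bounded variables, together with \eqref{eq:z}, gives
\begin{equation}\label{eq:win}
\|\rho^0_m\|_4\le e^{-\omega(t-s)}\|\rho_m(s)\|_4+CN^{-1/2},\qquad \|\rho_m(t)-\rho^0_m\|_4\le Cg\omega(t-s)\Theta .
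\end{equation}
Initially $\|\rho_m(0)\|_4\le e^{-\Lambda^2/2}+CN^{-1/2}\lesssim N^{-1/2}$. Choosing $s=(t-1/\omega)\vee0$ in \eqref{eq:win}, we find $\Theta\le(e^{-1}+Cg)\Theta+CN^{-1/2}$. Since $g\to0$, this proves the first claim. In particular, $F_1,F_2,F_3$ are bounded in $L^2$.

Now let $t-s=\tau:=g^{-1/2}/\omega$, which tends to zero. By \eqref{eq:z} we have $|z_1(t)-z_1^0|\le\sqrt{2g}$. Together with \eqref{eq:win}, this gives $\|F(t)-F^0\|_2\lesssim g^{1/2}$.

Since $F_1=\frac1N\sum_{j\ne l}z_j\bar z_l$, we have $\E_sF_1^0=e^{-2\omega\tau}F_1(s)$. In $F_2^0$ and $F_3^0$ we remove the term $j=1$ from the sums $\rho^0_m$, at a cost $O(N^{-1/2})$ in $L^2$. The factor $z_1^0$ is then conditionally independent of the rest, and $|\E_s(z_1^0)^m|\le e^{-\omega\tau}$ for $m=1,2$. In all three cases,
\[
\|\E_sF(t)\|_2\lesssim g^{1/2}+e^{-g^{-1/2}}+N^{-1/2}=:o_N\to0 .
\]
By the tower property this holds whenever $t-s\ge\tau$. Therefore
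\[
\E\Big|\int_0^tF\,ds\Big|^2\le2\iint_{0<r<r'<t}\|F(r)\|_2\,\|\E_rF(r')\|_2\,dr\,dr'\lesssim\tau+o_N\to0.\qedhere
\]
\end{proof}

\appendix
\section{Appendix}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:diff}]
Let $\mathcal B=C_b((0,T];L^1)$. The map $\mu\mapsto(P_t\mu)_t$ is bounded and linear from signed measures into $\mathcal B$. The bilinear map
\[
\Gamma(\sigma,\sigma')_t=\int_0^t\nabla\cdot P_{t-s}\big((K*\sigma_s)\sigma'_s\big)\,ds
\]
takes values in $\mathcal B$ and satisfies
\[
\|\Gamma(\sigma,\sigma')_t\|\lesssim\|K\|_\infty\int_0^t(t-s)^{-1/\alpha}\|\sigma_s\|\,\|\sigma'_s\|\,ds .
\]
So \eqref{eq:dec} is a continuous quadratic equation in $\mathcal B^N$, which has at most one solution by Gronwall's inequality. Its linearization is the identity plus a Volterra operator with an integrable kernel, and is therefore invertible. The implicit function theorem gives the claim.
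\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:loc}]
By \eqref{eq:b} and \eqref{eq:crude}, there is a constant $C_0$, independent of $x$, such that $\|b^j_t\|_\infty\le C_0t^{-\gamma}$ and $\|c^i_t\|_\infty\le C_0t^{-\gamma}h(t)$. Equations \eqref{eq:dec} and \eqref{eq:m} give the inequalities between measures
\begin{align*}
\mu^j_t&\le\delta_{x_j}*P_t\pi^j+C_0\int_0^ts^{-\gamma}\,|\nabla p_{t-s}|*\mu^j_s\,ds,\\
|J^i_t|&\le C_0t^{-\gamma}\Big(\delta_{x_i}*|P_t\eta|+h(t)\mu^i_t+\int_0^t|\nabla p_{t-s}|*|J^i_s|\,ds\Big).
\end{align*}
Define $\bar\mu^j$ and then $\bar J$ as the Neumann series that solve
\begin{align*}
\bar\mu^j_t&=P_t\pi^j+C_0\int_0^ts^{-\gamma}\,|\nabla p_{t-s}|*\bar\mu^j_s\,ds,\\
\bar J_t&=C_0t^{-\gamma}\Big(|P_t\eta|+h(t)\bar\mu^i_t+\int_0^t|\nabla p_{t-s}|*\bar J_s\,ds\Big).
\end{align*}
These measures do not depend on $x$. Note that $t^{-\gamma}\|\nabla p_{t-s}\|_{L^1}\lesssim(t-s)^{\vartheta-1}$. So both integral operators are dominated by $C\I$, when they act on the masses $t^{-\gamma}\|\bar\mu^j_t\|$ and $\|\bar J_t\|$ respectively. The series therefore converge. Lemma~\ref{lem:gr} and \eqref{eq:h2} give $\|\bar\mu^j_t\|\lesssim1$ and $\|\bar J_t\|\lesssim t^{-\gamma}h(t)$.

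The integral operators preserve order and commute with translations. We iterate the two inequalities $n$ times. The mass of the remainder is bounded by $(C\I)^n$ applied to a multiple of $t^{-\gamma}$, which tends to zero. This proves the domination.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BDJ} D.~Bresch, M.~Duerinckx, P.-E.~Jabin. A duality method for mean-field limits with singular interactions. arXiv preprint, 2024.
\bibitem{BJW} D.~Bresch, P.-E.~Jabin, Z.~Wang. Mean field limit and quantitative estimates with singular attractive kernels. \emph{Duke Math. J.} 172 (2023).
\bibitem{CC} G.~Cannizzaro, K.~Chouk. Multidimensional SDEs with singular drift and universal construction of the polymer measure with white noise potential. \emph{Ann. Probab.} 46 (2018).
\bibitem{Ca} T.~Cavallazzi. Quantitative weak propagation of chaos for stable-driven McKean--Vlasov SDEs. arXiv preprint, 2022.
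\bibitem{CST} J.-F.~Chassagneux, L.~Szpruch, A.~Tse. Weak quantitative propagation of chaos via differential calculus on the space of measures. \emph{Ann. Appl. Probab.} 32 (2022).
\bibitem{CJM} P.-\'E.~Chaudru de Raynal, J.-F.~Jabir, S.~Menozzi. Multidimensional stable driven McKean--Vlasov SDEs with distributional interaction kernel: a regularization by noise perspective. arXiv preprint, 2022.
\bibitem{CM} P.-\'E.~Chaudru de Raynal, S.~Menozzi. On multidimensional stable-driven stochastic differential equations with Besov drift. \emph{Electron. J. Probab.} 27 (2022).
\bibitem{DD} F.~Delarue, R.~Diel. Rough paths and 1d SDE with a time dependent distributional drift: application to polymers. \emph{Probab. Theory Related Fields} 165 (2016).
\bibitem{DT} F.~Delarue, A.~Tse. Uniform in time weak propagation of chaos on the torus. arXiv preprint, 2021.
\bibitem{GLM} L.~Galeati, K.~L\^e, A.~Mayorcas. Quantitative propagation of chaos for singularly interacting particle systems driven by fractional Brownian motion. arXiv preprint, 2024.
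\bibitem{Ha} Y.~Han. Entropic propagation of chaos for mean field diffusion with $L^p$ interactions via hierarchy, linear growth and fractional noise. arXiv preprint, 2022.
\bibitem{HJMRZ} Z.~Hao, J.-F.~Jabir, S.~Menozzi, M.~R\"ockner, X.~Zhang. Propagation of chaos for moderately interacting particle systems related to singular kinetic McKean--Vlasov SDEs. arXiv preprint, 2024.
\bibitem{HRZ} Z.~Hao, M.~R\"ockner, X.~Zhang. Strong convergence of propagation of chaos for McKean--Vlasov SDEs with singular interactions. \emph{SIAM J. Math. Anal.} 56 (2024).
\bibitem{He} D.~Henry. \emph{Geometric Theory of Semilinear Parabolic Equations}. Lecture Notes in Math. 840, Springer, 1981.
\bibitem{JPS} P.-E.~Jabin, D.~Poyato, J.~Soler. Mean-field limit of non-exchangeable systems. \emph{Comm. Pure Appl. Math.} 78 (2025).
\bibitem{JW} P.-E.~Jabin, Z.~Wang. Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels. \emph{Invent. Math.} 214 (2018).
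\bibitem{KP22} H.~Kremp, N.~Perkowski. Multidimensional SDE with distributional drift and L\'evy noise. \emph{Bernoulli} 28 (2022).
\bibitem{KP23} H.~Kremp, N.~Perkowski. Rough weak solutions for singular L\'evy SDEs. arXiv preprint, 2023.
\bibitem{La} D.~Lacker. Hierarchies, entropy, and quantitative propagation of chaos for mean field diffusions. \emph{Probab. Math. Phys.} 4 (2023).
\bibitem{La2} D.~Lacker. Independent projections of diffusions: gradient flows for variational inference and optimal mean field approximations. arXiv preprint, 2023.
\bibitem{MMW} S.~Mischler, C.~Mouhot, B.~Wennberg. A new approach to quantitative propagation of chaos for drift, diffusion and jump processes. \emph{Probab. Theory Related Fields} 161 (2015).
\bibitem{Oe} K.~Oelschl\"ager. A law of large numbers for moderately interacting diffusion processes. \emph{Z. Wahrsch. Verw. Gebiete} 69 (1985).
\bibitem{ORT} C.~Olivera, A.~Richard, M.~Toma\v sevi\'c. Quantitative particle approximation of nonlinear Fokker--Planck equations with singular kernel. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 24 (2023).
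\bibitem{Sa} S.~Salem. Propagation of chaos for fractional Keller Segel equations in diffusion dominated and fair competition cases. \emph{J. Math. Pures Appl.} 132 (2019).
\bibitem{Sz} A.-S.~Sznitman. Topics in propagation of chaos. Lecture Notes in Math. 1464, Springer, 1991.
\bibitem{To} M.~Toma\v sevi\'c. Propagation of chaos for stochastic particle systems with singular mean-field interaction of $L^q$--$L^p$ type. \emph{Electron. Commun. Probab.} 28 (2023).
\bibitem{Wa} S.~Wang. Sharp local propagation of chaos for mean field particles with $W^{-1,\infty}$ kernels. arXiv preprint, 2024.
\end{thebibliography}

\end{document}
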